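\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\Ha}{\mathcal H}
\newcommand{\Su}{\mathsf S}
\newcommand{\er}{\mathfrak e}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\pr}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\begin{document}
\title[The two-dimensional Vlasov--Maxwell system]{Long-time dynamics of the relativistic Vlasov--Maxwell system in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large-time behavior of small, smooth, compactly supported charged plasmas governed by the two-dimensional relativistic Vlasov--Maxwell system. No symmetry is assumed. Momenta grow logarithmically, and $p/\log t$ has an explicit isotropic limit law that depends only on the total charge. The charge density approaches an explicit profile in $L^1$, and its maximum is $t^{-2}(\log t)^{2+o(1)}$, so the free decay rate fails. The distribution function scatters after a symplectic correction built from the evolving field. The proof combines this correction with a logarithmic Lipschitz estimate with explicit constant on the hyperbolic plane, and with a nonlinear decay mechanism for a part of the field that the linear Maxwell equations do not damp.
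\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
We consider the relativistic Vlasov--Maxwell system in two space dimensions,
\begin{subequations}\label{VM}
\begin{align}
&\pr_tf+\hat p\cdot\nabla_xf+(E-B\hat p^\perp)\cdot\nabla_pf=0,\qquad (\rho,J)=\int_{\R^2}(1,\hat p)f\,dp,\\
&\pr_tE+\nabla^\perp B=-J,\qquad \pr_tB+\curl E=0,\qquad \dv E=\rho .
\end{align}
\end{subequations}
Here $f(t,x,p)\geq0$, $(x,p)\in\R^2\times\R^2$, $\la p\ra=(1+|p|^2)^{1/2}$, $\hat p=p/\la p\ra$ and $p^\perp=(-p_2,p_1)$. The charge
\[
M:=\iint f\,dx\,dp
\]
is conserved, as are all $L^q$ norms of $f$. Energy is conserved locally. The total energy is infinite when $M>0$, because $E$ then has a tail of size $M/|x|$.

\subsection{Physical origin}
The system describes a collisionless plasma of one species that is invariant in one direction and has no motion in that direction. The Coulomb field stores the energy $\frac{M^2}{4\pi}\log t$ between the radii $1$ and $t$, and an expanding plasma releases this energy. The particles are therefore accelerated without bound, however small the data are.

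\subsection{Hyperbolic variables; the asymptotic regime}
Let $\Hy=\{y\in\R^{1+2}:y_0^2-y_1^2-y_2^2=1,\ y_0>0\}$ be the hyperbolic plane. Its points label the free rays. Inside the light cone we write
\[
(t,x)=sy,\qquad s=\sqrt{t^2-|x|^2}=s_0e^{\tau},\qquad (\la p\ra,p)=\la w\ra y+w,\quad w\in T_y\Hy,
\]
where $s_0$ is a large constant. Let $U=(\E,\B)$ be $s$ times the electric and magnetic fields seen by the observer moving along the ray $y$. Then $f=f(\tau,y,w)$ is constant along the curves
\begin{equation}\label{char}
\dot y=\hat w,\qquad \dot w=-w+\E-\B\hat w^\perp,
\end{equation}
where the dot on $w$ is the covariant derivative in $\tau$. With $(m,j)=s^2\int(1,\hat w)f\,dw$, the field equations become
\begin{equation}\label{max}
\pr_\tau\E+\nabla^\perp\B=-j,\qquad \pr_\tau\B+\B+\curl\E=0,\qquad \dv\E=m .
\end{equation}
In three dimensions the force in \eqref{char} would carry a factor $e^{-\tau}$. Here the system is autonomous, and the rays are bent at leading order.

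The friction in \eqref{char} suggests $w\approx\E$, hence $\dot m\approx-m^2$ along trajectories and $m\approx1/\tau$. The plasma should then fill a region of $\Hy$ of area $M\tau$. We prove this and show that the region is asymptotically a disc.

\subsection{Main results}
Fix $R\geq1$. We choose the origin of time so that the data $(f_0,E_0,B_0)$ are given at $t=2R$. We assume that they are smooth, that $f_0\geq0$ and $\dv E_0=\int f_0\,dp$, and that
\begin{equation}\label{data}
\begin{gathered}
\operatorname{supp}f_0\subset\{|x|,|p|\leq R\},\qquad (E_0,B_0)=\Big(\frac{M}{2\pi}\frac{x}{|x|^2},0\Big)\ \text{ for }|x|\geq R,\\
\|f_0\|_{C^{12}}+\|(E_0,B_0)\|_{C^{12}}\leq RM .
\end{gathered}
\end{equation}
These conditions are invariant under multiplication of the data by a positive constant.

\begin{theorem}[Decay and universal profile]\label{thm:main}
For every $R\geq1$ there is $M_0>0$ such that, if \eqref{data} holds with $0<M\leq M_0$, the solution of \eqref{VM} is global and smooth and has the following properties as $t\to\infty$.

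\textup{(i)} For every bounded continuous function $\varphi$ on $\R^2$,
\begin{equation}\label{law}
\iint\varphi\Big(\frac{p}{\log t}\Big)f(t,x,p)\,dx\,dp\ \longrightarrow\ \int_{|\xi|\leq M/2\pi}\varphi(\xi)\,\frac{d\xi}{|\xi|}.
\end{equation}

\textup{(ii)} We have $\|\rho(t)-\rho_*(t)\|_{L^1(\R^2)}\to0$, where
\[
\rho_*(t,x):=\frac{t}{(t^2-|x|^2)^{3/2}\log t}\quad\text{if }\ 1-\frac{|x|^2}{t^2}\geq\Big(\frac{2\pi}{M\log t}\Big)^2,
\]
and $\rho_*:=0$ otherwise.

\textup{(iii)} With positive constants $c,C$ depending on the data, for large $t$,
\begin{gather*}
c\log t\leq\max_{\operatorname{supp}f(t)}|p|\leq C\log t\,(\log\log t)^3,\\
c\,\frac{\log^2t}{t^2}\leq\|\rho(t)\|_{L^\infty}\leq C\,\frac{\log^2t}{t^2}(\log\log t)^9 .
\end{gather*}
In each cone $|x|\leq\kappa t$ with $\kappa<1$, we have $|E|+|B|\leq C_\kappa t^{-1}(\log t)^{-3/5}$.
\end{theorem}

Thus the macroscopic limit retains only the charge and the rest frame of the Coulomb tail. The next theorem shows that the microscopic distribution survives in suitable coordinates.

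\begin{theorem}[Modified scattering]\label{thm:scat}
In the setting of Theorem \ref{thm:main}, there is a smooth vector field $u$ on $[0,\infty)\times\Hy$ with $\|u(\tau)\|_{W^{1,\infty}}\leq C(1+\tau)^{-3/5}$ and
\begin{equation}\label{HJ}
\pr_\tau u+u+\nabla\la u\ra=\E,\qquad \curl u=-\B .
\end{equation}
Let $Y_\tau$ be the flow of $\hat u$. There is a compactly supported Lipschitz function $f_\infty$ on $T\Hy$, with the same $L^q$ norms as $f_0$, such that for every $\kappa<1$,
\begin{equation}\label{scat}
f\Big(\tau,\,Y_\tau(\alpha),\,u(\tau,Y_\tau(\alpha))+s^{-1}\,dY_\tau(\alpha)^{-T}\zeta\Big)=f_\infty(\alpha,\zeta)+\mathcal O_{L^\infty_{\alpha,\zeta}}(s^{-\kappa}).
\end{equation}
\end{theorem}

The correction $u$ is defined from the solution; we do not express it in terms of $f_\infty$. We also do not know whether the powers of $\log\log t$ in Theorem \ref{thm:main} can be removed.

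\subsection{Previous work on Vlasov--Maxwell}
Global regularity in two dimensions is due to Glassey and Schaeffer \cite{GSc}; see also Luk and Strain \cite{LS}. These works do not describe the large-time behavior. In three dimensions, the decay of small solutions goes back to Glassey and Strauss \cite{GSt87}. For modified scattering in that setting we refer to Bigorgne \cite{Big} and to the recent paper \cite{MPB}. There the momenta converge.

The closest result in the plane is due to Ben-Artzi, Morisse and Pankavich \cite{BMP}. They study radial solutions, of any size and with angular momentum bounded below, of the electrostatic model obtained by dropping $B$. They prove that the largest radial momentum is comparable to $\log t$ and that $t^{-2}\les\|\rho(t)\|_{L^\infty}\les t^{-1}$. They raise as an open problem whether the distribution function, or its spatial average, converges after a modification. Theorems \ref{thm:main} and \ref{thm:scat} answer both questions for small data, without symmetry and for the full Maxwell system. For nonrelativistic planar models, see the Lyapunov functionals of Dolbeault and Rein \cite{DR} and the scattering result for screened interactions in \cite{IRW}. We know of no earlier asymptotic result for \eqref{VM} without symmetry.

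\subsection{Ideas of the proof}
We work on hyperboloids, as in Klainerman \cite{Kl}.

\medskip
\paragraph{\bf The symplectic correction}
Our starting point is an idea of Huang and Xie \cite{HX1}. They remove a nonintegrable force by a generating function built from the evolving solution, and use the corrected variables already in the global estimates. In \cite{HX2} they let the action solve a Hamilton--Jacobi equation. We use a family of solutions $u^a$ of the relativistic Hamilton--Jacobi equation \eqref{HJ} and write $f$ as a superposition of streams carried by their graphs, in the manner of Zakharov \cite{Za} and Grenier \cite{Gr}. The electric field cancels in the difference of two streams, so the streams merge exponentially fast in $\tau$. The symplectic condition $\curl u^a=-\B$, familiar from irrotational Euler--Maxwell flows \cite{GM}, and a cancellation in the equation for $\dv u^a$ prevent any loss of derivatives.

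\medskip
\paragraph{\bf The Lipschitz estimate}
The graphs must not fold. We control $\nabla u$ by a logarithmic inequality of Beale--Kato--Majda type \cite{BKM}, which in general allows double exponential growth. Here the bound $m\leq(1+o(1))/\tau$ and the explicit kernel give, roughly,
\[
\|\nabla u(\tau)\|_{L^\infty}\leq\frac1{\pi\tau}\int_0^\tau\|\nabla u\|_{L^\infty}+\text{other terms}.
\]
Smallness of the data does not reduce the constant $1/\pi$. The rate $\tau^{-3/5}$ can be propagated because $1/\pi<2/5$.

\medskip
\paragraph{\bf The harmonic field}
On $\Hy$ there is an infinite-dimensional space of $L^2$ fields with zero divergence and curl. They are stationary solutions of \eqref{max} without sources, so the corresponding part of $\E$ has no linear decay. We show that the plasma screens it. Conservation of energy and the density bound force $m$ to be close to a uniform disc, an argument modeled on the second-moment method of Bertozzi, Laurent and L\'eger \cite{BLL} for the aggregation equation. This gives only the rate $\tau^{-1/2}$, up to a logarithm, which is not square integrable. An approximate conservation law for the unoccupied area improves the rate to $\tau^{-2/3}$, again up to logarithms.

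\subsection{Organization of the paper}
Section \ref{sec:pre} contains the linear estimates on $\Hy$. Section \ref{sec:gwp} constructs the streams and closes the bootstrap. Section \ref{sec:asy} proves the two theorems.

\section{Preliminaries}\label{sec:pre}
\subsection{Notation}
Let $(r,\theta)$ be geodesic polar coordinates on $\Hy$ about $(1,0,0)$, and set
\[
X:=\cosh r=t/s,\qquad z:=\tanh(r/2)\,e^{i\theta}.
\]
The area element is $dX\,d\theta$, the metric is $(1+X)^2|dz|^2$, and $1-|z|^2=2/(1+X)$. From now on, integrals, norms and covariant derivatives are taken on $\Hy$. We write $\|\cdot\|_q$ for the $L^q$ norm and $|\cdot|_{\rm op}$ for the operator norm of a $2$-tensor. For a function $\phi\geq0$ of $\tau$, let
\[
\Su\phi(\tau):=\sup_{0\leq\sigma\leq\tau}e^{-(\tau-\sigma)/4}\phi(\sigma).
\]
Since $\Su\Su=\Su$, an inequality $\phi\leq\psi+\frac12\Su\phi$ implies $\phi\leq2\Su\psi$.

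The constants denoted by $C$, $\mathcal O$ and $\les$ are absolute in Sections \ref{sec:pre}--\ref{sec:supp}. Those denoted by $C_*$ and $\les_*$ may also depend on $R$.

\subsection{Analysis on the hyperbolic plane}
Summing Euclidean inequalities over a cover by unit balls with bounded overlap gives the usual Sobolev, product and commutator estimates. In particular,
\begin{equation}\label{GN}
\|\phi\|_{W^{i,2n/i}}\les\|\phi\|_\infty^{1-i/n}\|\phi\|_{H^n}^{i/n}\quad(0\leq i\leq n),\qquad \|\nabla\phi\|_\infty\les\|\phi\|_\infty^{4/5}\|\phi\|_{H^6}^{1/5},
\end{equation}
and the Brezis--Gallouet inequality \cite{BG} holds:
\begin{equation}\label{BG}
\|\phi\|_\infty\les A\log^{1/2}\big(e+\|\phi\|_{H^2}/A\big)\qquad\text{if }\|\phi\|_{H^1}\leq A .
\end{equation}

We have $-\Delta\geq\frac14$, and $\Delta^{-1}$ has kernel $\frac1{2\pi}\log\tanh(\varrho/2)$, where $\varrho$ is the distance. Every $L^2$ vector field has the orthogonal decomposition
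\begin{equation}\label{hodge}
V=\nabla\Delta^{-1}\dv V+\nabla^\perp\Delta^{-1}\curl V+\Pi V,
\end{equation}
where $\Pi V$ has zero divergence and curl. By conformal invariance, the range of $\Pi$ has the orthogonal basis $\nabla\operatorname{Re}z^n$, $\nabla\operatorname{Im}z^n$, $n\geq1$, with squared norms $\pi n$. Elliptic regularity and the fact that $1/\sinh\varrho\in L^{4/3}$ give, for $n\geq0$,
\begin{equation}\label{ell}
\|V\|_{H^n}\les\|\dv V\|_{H^{n-1}}+\|\curl V\|_{H^{n-1}}+\|\Pi V\|_2,\qquad \|\nabla\Delta^{-1}\phi\|_\infty\les\|\phi\|_4 .
\end{equation}

\begin{lemma}\label{lem:log}
Suppose that $\phi$ takes values in an interval of length $A$ containing $0$, and that $\|\phi\|_{H^6}\leq N$ with $N\geq A$. Then
\[
|\nabla^2\Delta^{-1}\phi|_{\rm op}\leq\frac{A}{5\pi}\log\frac NA+C\big(A+\|\phi\|_4\big).
\]
\end{lemma}
\begin{proof}
Let $\xi$ be a unit vector at $y$, and use polar coordinates $(\varrho,\omega)$ about $y$ with $\omega$ measured from $\xi$. Differentiating the kernel twice gives
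\[
\nabla^2\Delta^{-1}\phi(\xi,\xi)=\frac{\phi(y)}2-\frac1{2\pi}\int_0^\infty\coth\varrho\int_0^{2\pi}\phi\cos2\omega\,d\omega\,d\varrho .
\]
Put $\varrho_0=(A/N)^{1/5}$. Constants may be subtracted from $\phi$ in the inner integral. Subtracting $\phi(y)$, we see from \eqref{GN} that $\varrho\leq\varrho_0$ contributes $\mathcal O(\varrho_0\|\nabla\phi\|_\infty)=\mathcal O(A)$. Subtracting the midpoint of the interval, we bound the inner integral by $\frac A2\int|\cos2\omega|\,d\omega=2A$. Hence $\varrho_0\leq\varrho\leq1$ contributes at most $\frac A\pi(1+\log\varrho_0^{-1})$. The range $\varrho\geq1$ contributes $\mathcal O(\|\phi\|_4)$ by H\"older's inequality.
\end{proof}

\subsection{The Maxwell equations on hyperboloids}
We first indicate how \eqref{char} and \eqref{max} are obtained. The component of $\frac d{d\tau}(\la w\ra y+w)$ tangent to $\Hy$ is $w+\dot w$. Equating it with $s$ times the Lorentz force gives \eqref{char}. The Faraday form is $s(\E^\flat\wedge d\tau+\B\,{\rm vol}_\Hy)$, and its Hodge dual is, up to sign, $(\E^\perp)^\flat+\B\,d\tau$. Taking exterior derivatives gives \eqref{max}.

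\begin{lemma}\label{lem:max}
If $\pr_\tau\E+\nabla^\perp\B=G_1$ and $\pr_\tau\B+\B+\curl\E=G_2$, then for $0\leq n\leq7$,
\[
\|\B\|_{H^n}+\|\curl\E\|_{H^{n-1}}\les e^{-\tau/4}\|(\E,\B)(0)\|_{H^n}+\Su\|(G_1,G_2)\|_{H^n}.
\]
\end{lemma}
\begin{proof}
Let $k=\sqrt{-\Delta}\geq\frac12$. The pair $(k^{-1}\curl\E,\B)$ solves a linear system with matrix $L=\left(\begin{smallmatrix}0&k\\-k&-1\end{smallmatrix}\right)$ and source $(k^{-1}\curl G_1,G_2)$. With $\omega=(k^2-\frac14)^{1/2}$,
\[
e^{\tau L}=e^{-\tau/2}\Big(\cos\omega\tau+\frac{\sin\omega\tau}{\omega}\big(L+\tfrac12\big)\Big)=\mathcal O(e^{-\tau/3})
\]
uniformly in $k\geq\frac12$. The spectral theorem and Duhamel's formula give the claim.
\end{proof}

\section{Global well-posedness and decay estimates}\label{sec:gwp}
Throughout, $\delta>0$ is a sufficiently small absolute constant.

\subsection{Local theory}
We use the standard Sobolev energy theory for the Vlasov--Maxwell system, on either foliation. It gives local existence, uniqueness and finite speed of propagation. On a fixed time interval, sufficiently small data give a solution bounded by a constant times the data. A smooth solution continues as long as its momentum support and the $W^{1,\infty}$ norm of its field stay bounded, since these control $\nabla f$ and then, by tame estimates, all higher norms.

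For $|x|\geq t-R$ we have $f=0$, and the field is the static Coulomb field. Hence
\begin{equation}\label{coul}
f=0,\qquad\B=0,\qquad\E=\frac{M}{2\pi\sinh r}\,\pr_r\qquad\text{for }r\geq\tau+\log(s_0/R).
\end{equation}
In particular $U(\tau)$ lies in every $H^n(\Hy)$.

\begin{proposition}\label{prop:loc}
There are $s_0,r_0,C_\sharp$, depending only on $R$, with the following property. If $M$ is small and $\ep:=C_\sharp M$, the solution exists up to $\tau=0$, and
\[
s_0^2f(0,y,w)\,dw=\int_{\mathsf A}m_0^a(y)\,\boldsymbol\delta_{u_0^a(y)}(dw)\,da .
\]
Here $da$ is the normalized area on a closed disc $\mathsf A\subset\R^2$ centered at $0$, and $\boldsymbol\delta$ is the Dirac mass. The functions $m_0^a\geq0$ are supported in $r\leq r_0$, $\curl u_0^a=-\B(0)$, and $u_0^0$ is rotation invariant outside a compact set. Moreover, $\|u_0^a\|_{H^8}\leq\delta^2$ and
\[
M+\|m_0^a\|_{H^7}+\|U(0)\|_{H^7}+\|u_0^0\|_{H^8}+\|\dv u_0^0\|_1\leq\delta\ep .
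\]
\end{proposition}
\begin{proof}
The region $\{|x|\leq t-R,\ s\leq s_0\}$ lies in $t\leq s_0^2$. For fixed $s_0$ and small $M$, the solution exists there and has size $C(R,s_0)M$ in $C^9$. On the support of $f$ we then have $|p|\leq R+1$ and $|x-t\hat p|\leq4R$. For large $s_0$ this gives $r\leq r_0(R)$ and $|w|\leq C(R)/s_0$ at $\tau=0$.

Write $\B(0)$ as a radial bump function plus a compactly supported function of mean zero. The first is the curl of a rotation invariant, divergence-free field, and the second is the curl of a compactly supported field. This defines $u_0^0$, of size $C(R,s_0)M$. Set $u_0^a=u_0^0+\nabla\big(\chi\,(a_1y_1+a_2y_2)\big)$, where $\chi\in C_c^\infty$ equals $1$ on $r\leq r_0+1$. For $r\leq r_0$, the map $a\mapsto u_0^a(y)$ is an affine isomorphism, and a disc $\mathsf A$ of radius $C(R)/s_0$ covers the support of $f$. We take
\[
m_0^a(y)=s_0^2\,|\mathsf A|\,|\det\pr_au_0^a(y)|\,f(0,y,u_0^a(y)).
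\]
The bounds follow by choosing $s_0$ large, then $C_\sharp$ large, and then $M$ small.
\end{proof}

It remains to construct the solution for all $\tau\geq0$. By \eqref{coul} and uniqueness, it then joins the local solution and the exterior Coulomb field to form a global solution of \eqref{VM}.

\subsection{The symplectic correction}
Put $v^a=\widehat{u^a}$, $\gamma^a=\la u^a\ra$ and $D^a=\pr_\tau+\nabla_{v^a}$. We define the streams by
\begin{equation}\label{stream}
D^au^a+u^a=\E-\B(v^a)^\perp,\qquad D^am^a+m^a\dv v^a=0,
\end{equation}
with the data of Proposition \ref{prop:loc}. They remain smooth while $\|u^a\|_{W^{1,\infty}}$ is bounded. The graph of $u^a$ is invariant under \eqref{char}, and so is the measure $s^2dw\,dy$. Thus the decomposition of $f$ persists, and
\[
m=\int_{\mathsf A}m^a\,da,\qquad j=\int_{\mathsf A}m^av^a\,da .
\]

Let $W^a:=(u^a,\nabla u^a,U)$. We write $Q^a$ for any finite sum of products of two components of $W^a$, with coefficients that are smooth functions of $u^a$. For $\|W^a\|_\infty\leq1$ we have
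\begin{equation}\label{Q}
|Q^a|\les|W^a|^2,\qquad\|Q^a\|_{H^n}\les\|W^a\|_\infty\|W^a\|_{H^n}.
\end{equation}

\begin{lemma}\label{lem:struct}
Each $u^a$ satisfies \eqref{HJ}. The function $\Theta^a:=\dv u^a+v^a\cdot(\E-\nabla\gamma^a)$ satisfies
\begin{equation}\label{ray}
D^a\Theta^a+\Theta^a=m-v^a\cdot j+Q^a,\qquad \dv u^a=\Theta^a+Q^a,\qquad\dv v^a=\Theta^a+Q^a .
\end{equation}
With $\Ha:=\Pi\E$, we also have
\begin{equation}\label{Piu}
(\pr_\tau+1)\Pi u^a=\Ha .
\end{equation}
\end{lemma}
\begin{proof}
We drop the index $a$. Let $\omega=\curl u+\B$. Since $\nabla_vu=\nabla\gamma+(\curl u)v^\perp$,
\[
\pr_\tau u+u+\nabla\gamma=\E-\omega v^\perp .
\]
Taking the curl and using \eqref{max} gives $\pr_\tau\omega+\omega+\dv(\omega v)=0$. Hence $\omega=0$, which proves \eqref{HJ}. Applying $\Pi$ gives \eqref{Piu}, because $\gamma-1\in H^1$.

The last two identities in \eqref{ray} are immediate. Using \eqref{stream}, \eqref{max} and $D\gamma=v\cdot(\E-u)$, we find
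\begin{align*}
D\dv u&=-\dv u+m+v\cdot\nabla^\perp\B+Q=-\Theta+m-v\cdot j-v\cdot\pr_\tau\E+Q,\\
D(v\cdot\E)&=v\cdot\pr_\tau\E+v\cdot\nabla_v\E+Q,\\
D(v\cdot\nabla\gamma)&=v\cdot\nabla_v\E+Q .
\end{align*}
The derivatives of $\E$ cancel in $D\Theta$, and \eqref{ray} follows.
\end{proof}

If $\mathcal A$ is a vector potential with $\E=-(\pr_\tau+1)\mathcal A$ and $\B=\curl\mathcal A$, then \eqref{HJ} says that $s(u^a+\mathcal A)=\nabla S^a$ with $\pr_\tau S^a+s\gamma^a=0$. Thus $S^a$ is the generating function of the correction.

\subsection{The bootstrap and the merging of the streams}
We write $u,v,D,W,Q,\Theta$ for the quantities of the reference stream $a=0$. The letter $m$ always denotes the total density. Let $K\geq1/\delta$ be large depending on $R$, and let $M$ be so small that $K^2\ep\leq\delta^2$. Set
\[
\Lambda:=1+\ep\tau,\quad\ell:=\log(e\Lambda),\quad\mu:=\ep\Lambda^{-1},\quad\lambda:=K\ep\Lambda^{-3/5},\quad\beta:=\delta\ep\Lambda^{-11/10}.
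\]
The negative powers of $\Lambda$ that occur below are fixed by $\Su$. We shall use $\mu'=-\mu^2$, $\int_0^\infty\beta=10\delta$, and
\begin{equation}\label{weights}
\mu\leq\lambda/K,\qquad \max\big\{\lambda^2,\ K\lambda\ep\Lambda^{-1/2},\ \delta\ep e^{-\tau/10}\big\}\leq\beta\leq\delta\mu .
\end{equation}
On an interval $[0,T]$ we assume, for all $a\in\mathsf A$,
\begin{subequations}\label{boot}
\begin{gather}
\|W^a\|_\infty\leq\delta,\qquad\|m^a\|_\infty\leq\ep,\label{boot1}\\
|u|,\ |\nabla u|_{\rm op},\ |U|\leq\lambda,\qquad\|\Ha\|_2\leq\lambda.\label{boot2}
\end{gather}
\end{subequations}
These hold strictly at $\tau=0$. The lemmas in the rest of this section assume \eqref{boot}.

\begin{lemma}\label{lem:slave}
For $0\leq n\leq7$ and $a\in\mathsf A$,
\[
\|W^a\|_{H^n}\les e^{-\tau/4}\|W^a(0)\|_{H^n}+\Su\|(m,j)\|_{H^n}+\lambda .
\]
\end{lemma}
\begin{proof}
The right side bounds $\|U\|_{H^n}$, by Lemma \ref{lem:max} and \eqref{ell}. It bounds $\|\Pi u^a\|_2$ by \eqref{Piu}. Since $\|j\|_\infty\leq\ep$, the energy estimate for \eqref{ray} gives
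\[
\frac d{d\tau}\|\Theta^a\|_{H^n}+\|\Theta^a\|_{H^n}\les\delta\|W^a\|_{H^n}+\|(m,j)\|_{H^n}.
\]
Here the commutator with $D^a$ is bounded by $\|v^a\|_{W^{1,\infty}}\|\Theta^a\|_{H^n}+\|v^a\|_{H^{n+1}}\|\Theta^a\|_\infty$. Finally, \eqref{ell}, \eqref{Q} and $\curl u^a=-\B$ give
\[
\|u^a\|_{H^{n+1}}\les\|\Theta^a\|_{H^n}+\|U\|_{H^n}+\|\Pi u^a\|_2+\delta\|W^a\|_{H^n}.
\]
Combining these bounds gives the claim with an extra term $C\delta\,\Su\|W^a\|_{H^n}$, which we absorb.
\end{proof}

\begin{lemma}\label{lem:merge}
Let $\er:=j-mv$. Then $\|m^a\|_{H^7}\les\delta\ep e^{C\delta\tau}$ and
\begin{gather}
\|u^a-u\|_{H^7}+\|v^a-v\|_{H^7}\les\delta^2e^{-\tau/9},\label{merge}\\
\|\er\|_{H^7}+\|\dv\er\|_1\les\delta\ep e^{-\tau/10}.\label{err}
\end{gather}
Moreover, $\|W^a\|_\infty\les\delta^2$ and $\|m^a\|_\infty\les\delta\ep$, which improves \eqref{boot1}.
\end{lemma}
\begin{proof}
Let $A=\sup_a\|m^a\|_{H^7}$ and $Z=\sup_a\|W^a\|_{H^7}$. We have $\|(m,j)\|_{H^7}\les A+\ep Z$, so Lemma \ref{lem:slave} gives $Z\les\delta^2+\Su A$. The energy estimate for the continuity equation is
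\[
\frac d{d\tau}\|m^a\|_{H^7}\les\delta A+\ep Z .
\]
Gr\"onwall's inequality yields $A\les\delta\ep e^{C\delta\tau}$ and $Z\les\delta^2e^{C\delta\tau}$.

The electric field drops out of the equation
\[
(D^a+1)(u^a-u)=-\nabla_{v^a-v}u-\B(v^a-v)^\perp .
\]
Hence $\|v^a-v\|_2\leq\|u^a-u\|_2\les\delta^2e^{-(1-C\delta)\tau}$. Interpolation with the $H^8$ bound given by $Z$ proves \eqref{merge}. Since $\er=\int m^a(v^a-v)\,da$, \eqref{err} follows.

By \eqref{merge}, $\|W^a\|_\infty\les\lambda+\delta^2e^{-\tau/9}\les\delta^2$, and $\int_0^T\|Q^a\|_\infty\les1$. Where $m^a>0$, \eqref{ray} and $|j|\leq m$ give
\[
D^a(\log m^a-\Theta^a)=-m+v^a\cdot j+Q^a\leq Q^a .
\]
Therefore $\|m^a\|_\infty\les\|m_0^a\|_\infty\les\delta\ep$.
\end{proof}

The total density and the reference stream thus satisfy
\begin{equation}\label{fluid}
Dm+m\dv v=-\dv\er,\qquad D\Theta+\Theta=m+q,\qquad |q|\les|W|^2+|\er|^2 .
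\end{equation}

\subsection{The density and the solenoidal field}
Let $\Theta_0$ solve $D\Theta_0+\Theta_0=m$ with zero initial data.

\begin{lemma}\label{lem:dens}
We have $0\leq m,\Theta_0\leq\mu+C\beta$, and
\begin{gather}
\|W\|_2\les K\ep\Lambda^{-1/2},\qquad\|\Theta\|_1+\|\Theta_0\|_1\les\ep,\qquad\|m\|_4+\|\Theta_0\|_4\les\ep\Lambda^{-3/4},\label{low}\\
\|\dv u-\Theta_0\|_{L^2\cap L^\infty}+\|\dv v-\Theta_0\|_\infty\les\beta .\label{divu}
\end{gather}
\end{lemma}
\begin{proof}
Let $n=me^{-\Theta}$. By \eqref{fluid}, \eqref{ray} and \eqref{weights}, $Dn=-n(m+\mathcal O(\beta))-e^{-\Theta}\dv\er$. Where $n\leq2\mu$ we have $m=n+\mathcal O(\lambda\mu)$, and hence
\[
Dn+n^2\leq C_0\big(\mu\beta+\delta\ep e^{-\tau/10}\big)
\]
with an absolute constant $C_0$. The function $\bar n=\mu+C_1(\beta-\delta\ep e^{-\tau/10})$, with $C_1=21C_0$, lies in $[\mu,2\mu]$ and satisfies
\[
\bar n'+\bar n^2\geq\tfrac9{10}C_1\mu\beta+\tfrac1{20}C_1\delta\ep e^{-\tau/10}.
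\]
Since $n(0)\les\delta\ep$ and $\bar n(0)=\ep$, comparison along trajectories gives $n\leq\bar n$. Thus $m\leq\mu+C\beta$. The same bound for $\Theta_0$ follows from $\int_0^\tau e^{-(\tau-\sigma)}\mu(\sigma)\,d\sigma\leq\mu+C\mu^2$.

Since $\|m\|_1=M\leq\ep$ and $|\dv v|\leq\frac12$, we have $\|\Theta_0\|_1\les\ep$. Interpolation gives the $L^4$ bounds and $\|j\|_2\leq\|m\|_2\les\ep\Lambda^{-1/2}$. Lemma \ref{lem:slave} with $n=0$ then bounds $\|W\|_2$. By \eqref{weights},
\begin{equation}\label{qbound}
\|(q,Q)\|_{L^2\cap L^\infty}\les\beta,\qquad\|(q,Q)\|_1\les\mu .
\end{equation}
The remaining bounds follow from $(D+1)(\Theta-\Theta_0)=q$, Proposition \ref{prop:loc} and \eqref{ray}.
\end{proof}

The next lemma gains a derivative because the source moves more slowly than light. This effect goes back to \cite{GSt86}; see also \cite{BGP}.

\begin{lemma}\label{lem:sol}
We have $\|\B\|_{H^1}+\|\curl\E\|_2\les\beta$.
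\end{lemma}
\begin{proof}
Call the left side $b$. By \eqref{ell}, $\|U\|_{H^1}\les b+\|m\|_2+\lambda$, so $\lambda\|U\|_{H^1}\les\lambda b+\beta$. Write $D=D^a+\nabla_{v-v^a}$ in $Dj=\int D(m^av^a)\,da$. Since $|D^a(m^av^a)|\les m^a|W^a|$, Lemma \ref{lem:merge} gives
\[
\|j\|_2+\|Dj\|_2\les\lambda\|m\|_2+\delta\ep e^{-\tau/10}\les\beta .
\]
We have $|v|+|\nabla v|+|\pr_\tau v|\les\lambda$. Applying $D$ to \eqref{max} therefore shows that $DU$ solves the system of Lemma \ref{lem:max} with a source of $L^2$ norm $\mathcal O(\|Dj\|_2+\lambda\|U\|_{H^1})$. Use that lemma with $n=0$, and then $\pr_\tau=D-\nabla_v$, to get
\[
\|\pr_\tau\B\|_2+\|\curl\pr_\tau\E\|_{H^{-1}}\les\beta+\Su(\lambda b).
\]
Now $\Delta\B=-\curl(\pr_\tau\E+j)$ and $\curl\E=-\pr_\tau\B-\B$. Hence $b\les\beta+\Su(\lambda b)$, and we absorb the last term.
\end{proof}

\subsection{Convergence to a disc}
We measure the unoccupied area by
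\[
h:=1+\Theta-m/\mu .
\]
This function is bounded, and $h(0)\geq0$. Since $(1/\mu)'=1$, \eqref{fluid} gives
\begin{equation}\label{void}
\pr_\tau h+\dv(hv)=\mathfrak q,\qquad\mathfrak q:=(\dv v-\Theta)+q+\Theta\dv v+\mu^{-1}\dv\er .
\end{equation}
By \eqref{qbound} and \eqref{err}, $\int_0^\tau\|\mathfrak q\|_1\les\ell$. Integrating \eqref{void} along the flow of $v$, we bound the negative part by $\|h_-\|_1\les\ell$. Together with \eqref{low}, this gives
\begin{equation}\label{excess}
\|(m-\mu)_+\|_1\les\mu\ell .
\end{equation}
The disc of density $\mu$ and charge $M$ is
\[
m_*:=\mu\mathbf 1_{\{X\leq X_*\}},\qquad X_*:=1+\frac M{2\pi\mu},\qquad\Lambda\les_*X_*\leq2\Lambda .
\]

\begin{proposition}\label{prop:disc}
We have
\begin{equation}\label{deficit}
\mathcal D:=\int|m-m_*|\,|X-X_*|\les_*\ep\ell,\qquad\Big\|\int_1^\infty|m-m_*|\,dX\Big\|_{L^2(d\theta)}\les_*\ep\Big(\frac\ell\Lambda\Big)^{1/2}.
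\end{equation}
\end{proposition}
\begin{proof}
Apply conservation of energy for \eqref{VM} between the hyperboloids $0$ and $\tau$, inside the cylinder $|x|\leq L$. For large $L$ no energy crosses the cylinder, by \eqref{coul}. The energy on the initial hyperboloid is at most $\frac{M^2}{4\pi}\log L+C_*\ep$.

On the hyperboloid $\tau$, the field energy per unit area of $\Hy$ is at least
\[
\tfrac12X|U|^2-\sinh r\,|\E_\theta\B|\geq\tfrac12X\E_r^2,
\]
where $\E_r,\E_\theta$ are the orthonormal polar components. Let $M(r)$ be the charge in the disc of radius $r$. Gauss's law and the Cauchy--Schwarz inequality give $\int\E_r^2\,d\theta\geq M(r)^2/(2\pi\sinh^2r)$. Also $M(r)^2\geq M^2-2M(M-M(r))$. Thus the field energy is at least
\[
\frac1{4\pi}\int_1^{\log(L/s)}M(r)^2\,dr\geq\frac{M^2}{4\pi}(\log L-\tau)-\frac M{2\pi}\int mr-C_*\ep .
\]
We have $r\leq\log(2X_*)+(X-X_*)_+$ and $\int m(X-X_*)_+\leq\mathcal D$. Hence the particle energy $\mathcal T$ on the hyperboloid satisfies
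\[
\mathcal T\leq\frac{M^2}{4\pi}\tau+M\mathcal D+C_*\ep\ell .
\]

A particle with $|w|\leq\frac12$ has energy
\[
\la p\ra\geq X-|w|X\geq X-\tfrac12(X-X_*)_+-|w|X_* .
\]
By \eqref{merge} and \eqref{low}, $\iint m^a|u^a|\,da\les\|m\|_2\|u\|_2+Me^{-\tau/9}\les\mu$. Therefore $\int mX\leq\mathcal T+\frac12\mathcal D+C\ep$. On the other hand,
\[
\int m_*X=M+\frac{M^2}{4\pi\mu}\geq\frac{M^2}{4\pi}\tau .
\]
The product $(m-m_*)(X-X_*)$ is negative only where $X<X_*$ and $m>\mu$. Since $m$ and $m_*$ have the same integral, \eqref{excess} gives
\[
\mathcal D\leq\int(m-m_*)X+2X_*\|(m-\mu)_+\|_1\leq(\tfrac12+M)\mathcal D+C_*\ep\ell .
\]
This proves the first bound. For the second, apply on each ray the inequality $(\int|\phi|\,dX)^2\leq8\mu\int|\phi|\,|X-X_*|\,dX$, valid when $|\phi|\leq2\mu$.
\end{proof}

\subsection{Decay of the harmonic field}

\begin{proposition}\label{prop:harm}
We have
\begin{gather}
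|u-\nabla\Delta^{-1}\Theta_0|\leq C\beta+C_*\ep\Big(\frac{\ell}{\Lambda X}\Big)^{1/2},\label{upoint}\\
\|\Ha\|_2\les_*K^{1/3}\ep\,\ell^{3/2}\Lambda^{-2/3}\les K^{-2/3}\lambda .\label{Hdecay}
\end{gather}
\end{proposition}
\begin{proof}
Let $c_n=\int mz^n$ for $n\geq1$. Integration by parts gives $\int\E\cdot\nabla z^n=-c_n$; the boundary term on a large circle vanishes by \eqref{coul}. Hence
\[
\Ha=-\frac1\pi\nabla\operatorname{Re}\sum_{n\geq1}\frac{\overline{c_n}z^n}n,\qquad\|\Ha\|_2^2=\sum_{n\geq1}\frac{|c_n|^2}{\pi n},\qquad|\Ha|\les X^{-1/2}\Big(\sum_{n\geq1}|c_n|^2\Big)^{1/2}.
\]
For a polynomial $\psi=\sum_{n\geq1}b_nz^n$ we have $\int m\psi=\int(m-m_*)\psi$. The Hardy--Littlewood maximal theorem \cite[Chapter 1]{Du} states that $\|\sup_X|\psi|\|_{L^2(d\theta)}\les(\sum|b_n|^2)^{1/2}$. By duality and \eqref{deficit},
\begin{equation}\label{hardy}
\sum_{n\geq1}|c_n|^2\les_*\ep^2\ell/\Lambda .
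\end{equation}
By \eqref{Piu}, $|\Pi u|$ is therefore bounded by the right side of \eqref{upoint}. The other terms in \eqref{hodge} are handled by \eqref{ell}, \eqref{divu} and Lemma \ref{lem:sol}. This proves \eqref{upoint}. With \eqref{low}, it implies
\begin{equation}\label{vout}
|v|\les_*\ep\Lambda^{-3/4}\qquad\text{for }X\geq X_*/4 .
\end{equation}

We now improve the bound on the low modes. Let $\chi=\chi_0(X/X_*)$, where $\chi_0$ is smooth, vanishes on $[0,\frac14]$ and equals $1$ on $[\frac12,\infty)$. Set $I_n=\int(h-1)\chi z^n$. By \eqref{deficit} and \eqref{low},
\begin{equation}\label{inner}
\|m-\mu\|_{L^1(X\leq X_*/2)}\les_*\mu\ell,\qquad\|h\|_{L^1(X\leq X_*/2)}\les_*\ell .
\end{equation}
It follows that
\[
|c_n+\mu I_n|=\Big|\mu\int\Theta\chi z^n+\int(m-m_*)(1-\chi)z^n\Big|\les_*\mu\ell .
\]
By \eqref{coul}, Proposition \ref{prop:loc} and $|v|<1$, the fields $u$ and $h$ are rotation invariant outside a compact set. Since $z^n$ has zero angular mean, testing \eqref{void} against $\chi z^n$ produces no boundary term and gives
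\[
I_n'=\int\mathfrak q\chi z^n+\int h\chi\,v\cdot\nabla z^n+\int hz^nD\chi .
\]
The time integral of the first term is $\mathcal O(\ell)$. Since $\|\chi\nabla z^n\|_2\les nX_*^{-1/2}$, \eqref{low} bounds the second by $C_*Kn\mu$. In the third, $|D\chi|\les\mu+|v|$ and $D\chi$ is supported in $\frac14\leq X/X_*\leq\frac12$. So \eqref{vout} and \eqref{inner} bound it by $C_*\ell\ep\Lambda^{-3/4}$. As $|I_n(0)|\les1$, we obtain
\[
|I_n|\les_*\ell\,(Kn+\Lambda^{1/4}),\qquad|c_n|\les_*\ep\ell\,\big(Kn\Lambda^{-1}+\Lambda^{-3/4}\big).
\]
Use this for $n\leq n_*:=(\Lambda/K^2)^{1/3}$ and \eqref{hardy} for $n>n_*$. The result is
\[
\|\Ha\|_2^2\les_*\ep^2\ell^3\big(K^2n_*^2\Lambda^{-2}+\Lambda^{-3/2}+n_*^{-1}\Lambda^{-1}\big)\les K^{2/3}\ep^2\ell^3\Lambda^{-4/3}.\qedhere
\]
\end{proof}

\subsection{The Lipschitz estimate}
We need an energy estimate with an explicit leading constant.

\begin{lemma}\label{lem:H6}
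If $K$ is large, then $\|m\|_{H^6}+\|W\|_{H^6}\les K\ep\exp\big(\frac{61}4K\Lambda^{2/5}\big)$.
\end{lemma}
\begin{proof}
Let $N(\tau)=K\ep+\sup_{\sigma\leq\tau}\|\nabla^6m(\sigma)\|_2$. Since $\|m\|_2\les\ep$, interpolation gives $\|m\|_{H^6}\les N$ and $\|m\|_{H^5}\les K^{-1/6}N$. Also $\|j\|_{H^6}\les N+\ep\|W\|_{H^6}$, so Lemma \ref{lem:slave} gives $\|W\|_{H^6}\les N$.

Apply $\nabla^6$ to the first equation in \eqref{fluid}. Besides $-\nabla^6\dv\er$, the expression for $D\nabla^6m$ has three kinds of terms.

First, there are six contractions of $\nabla v$ with one index of $\nabla^6m$. Each is bounded by $\lambda|\nabla^6m|$, since $|\nabla v|_{\rm op}\leq|\nabla u|_{\rm op}$. Second, there is $(\dv v)\nabla^6m$, and $|\dv v|\les\mu\leq\lambda/K$.

Third, there are products of $\nabla^iv$ and $\nabla^lm$ with $l\leq5$ and $i+l\leq7$. These include the curvature terms. For $i\leq1$ their $L^2$ norm is $\mathcal O(\lambda\|m\|_{H^5})$. For $i\geq2$, put $\nu=(i-1)/6\in[\frac16,1]$. Then \eqref{GN} bounds their $L^2$ norm by
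\[
C\,\lambda^{1-\nu}N^\nu\cdot\mu^\nu N^{1-\nu}\les K^{-1/6}\lambda N .
\]
Altogether,
\[
\frac d{d\tau}\|\nabla^6m\|_2\leq(6+CK^{-1/6})\lambda N+C\ep e^{-\tau/10}.
\]
For large $K$ the first coefficient is at most $\frac{61}{10}$. Since $\int_0^\tau\lambda\leq\frac52K\Lambda^{2/5}$, Gr\"onwall's inequality gives the claim.
\end{proof}

\begin{proposition}\label{prop:global}
If $K$ is large and $M$ is small, depending on $R$, then the solution and all the streams are global. The bounds \eqref{boot} and the estimates of this section hold for all $\tau\geq0$.
\end{proposition}
\begin{proof}
Lemma \ref{lem:merge} improves \eqref{boot1}, and \eqref{Hdecay} improves the bound on $\Ha$. We estimate $u$, $\nabla u$ and $U$ through \eqref{hodge}.

By Lemma \ref{lem:dens}, $\dv u$ takes values in $[-C\beta,\mu+C\beta]$, an interval of length at most $1.01\mu$. Lemmas \ref{lem:log} and \ref{lem:H6} give
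\[
|\nabla^2\Delta^{-1}\dv u|_{\rm op}\leq\frac{1.01}{5\pi}\cdot\frac{61}4\,K\mu\Lambda^{2/5}+C\mu\log(K\Lambda)+C\ep\Lambda^{-3/4}\leq\big(0.99+CK^{-1/2}\big)\lambda .
\]
Here we used $K\mu\Lambda^{2/5}=\lambda$ and $1.01\cdot61/(20\pi)<0.99$.

All other contributions are $\les_*K^{-1/2}\lambda$. The fields $\nabla\Delta^{-1}\dv u$, $\nabla^\perp\Delta^{-1}\B$ and $\nabla\Delta^{-1}m$ are $\mathcal O(\ep\Lambda^{-3/4})$ by \eqref{ell}. The quantities $\B$, $\nabla\nabla^\perp\Delta^{-1}\B$ and $\nabla^\perp\Delta^{-1}\curl\E$ have $H^1$ norm $\mathcal O(\beta)$ by Lemma \ref{lem:sol}. By \eqref{BG} and Lemma \ref{lem:H6}, their maximum is $\mathcal O(\beta K^{1/2}\Lambda^{1/5})$. Finally, \eqref{ell}, \eqref{Piu} and \eqref{Hdecay} give
\[
\|\Ha\|_\infty+\|\Pi u\|_{W^{1,\infty}}\les_*K^{-2/3}\lambda .
\]

Thus \eqref{boot2} is strictly improved for large $K$. On bounded intervals, our estimates bound the momentum support and the $W^{1,\infty}$ norms of $U$ and of all $u^a$. The continuation criteria and a continuity argument complete the proof.
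\end{proof}

\section{Asymptotic profile and modified scattering}\label{sec:asy}
\subsection{Growth of the support}\label{sec:supp}

\begin{lemma}\label{lem:supp}
On the support of $m(\tau)$ we have $X\les_*\Lambda\ell^3$.
\end{lemma}
\begin{proof}
For large constants $r_1>r_0$ and $C_2$, let
\[
\bar r(\tau)=r_1+\log(\Lambda\ell^3)+C_2\int_0^\tau(\beta+e^{-\sigma/9})\,d\sigma,\qquad\bar r'=\mu+\frac{3\mu}\ell+C_2(\beta+e^{-\tau/9}).
\]
We claim that $v^a\cdot\pr_r<\bar r'$ on the circle $r=\bar r(\tau)$, for all $a$ and $\tau$. Suppose that this holds at all times before $\tau$. Then no trajectory of a stream has left the disc $r\leq\bar r$, so $m(\tau)$ and $\Theta_0(\tau)$ are supported in it.

The disc is convex, so a positive charge inside it produces a field with nonnegative outward component on the boundary. Comparing $\Theta_0$ with a constant density on the disc and using Gauss's law, we get on the circle
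\[
\pr_r\Delta^{-1}\Theta_0\leq\|\Theta_0\|_\infty\tanh(\bar r/2)\leq\mu+C\beta .
\]
There we also have $X\geq\frac12e^{r_1}\Lambda\ell^3$. By \eqref{upoint}, \eqref{merge} and $|v-u|\leq\lambda^3$,
\[
v^a\cdot\pr_r\leq\mu+C(\beta+e^{-\tau/9})+C_*e^{-r_1/2}\frac\mu\ell<\bar r' .
\]
The claim follows by continuity, and it implies the lemma.
\end{proof}

\subsection{Asymptotics of the density and the momenta}
From now on the solution is fixed, and constants may depend on it.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $t$ be large and $\bar\tau=\log(t/s_0)$. A characteristic $(y(\tau),w(\tau))$ in the support of $f$ reaches the time $t$ at the value $\tau_t$ determined by $\tau_t+\log X(y(\tau_t))=\bar\tau$. By Lemma \ref{lem:supp}, $0\leq\bar\tau-\tau_t\leq C\log\bar\tau$. By \eqref{boot2} and \eqref{merge}, $|w(\tau)|\leq C\tau^{-3/5}$. Hence the three points $y(\bar\tau)$, $y(\tau_t)$ and $(\la p(t)\ra,p(t))$ of $\Hy$ are at distance $o(1)$ from each other, uniformly over the support. Their Cartesian coordinates differ by $o(1)X(y(\bar\tau))$.

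The points $y(\bar\tau)$ are distributed with density $m(\bar\tau)$, and $\|m-m_*\|_1\to0$ by \eqref{deficit}. The image of $m_*(\bar\tau)\,dX\,d\theta$ under $(X,\theta)\mapsto(X/\log t,\theta)$ converges to Lebesgue measure on $[0,M/2\pi]\times[0,2\pi]$. This is the measure $d\xi/|\xi|$ in polar coordinates, so \eqref{law} holds. The same argument shows that the charge of $\rho(t)$ in $\{X>\frac M{2\pi}\log t\}$ tends to zero.

The Lorentz transformation of the current gives $\rho=s^{-2}(mX+j_r\sinh r)$. Since $|j|\leq o(1)\,m$, $s=t/X$ and $\tau_t\sim\log t$, Lemma \ref{lem:dens} yields
\begin{equation}\label{rhoup}
\rho(t,x)\leq(1+o(1))\frac{X^3}{t^2\log t}
\end{equation}
uniformly in $x$. The function $\rho_*$ equals $X^3/(t^2\log t)$ on $\{X\leq\frac M{2\pi}\log t\}$. Thus $\|(\rho-\rho_*)_+\|_{L^1(\R^2)}\to0$. At fixed $t$ we have $dx=t^2X^{-3}\,dX\,d\theta$, so $\int\rho_*\,dx\to M=\int\rho\,dx$. This proves (ii).

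The upper bounds on $|p|$ and $\rho$ in (iii) follow from Lemma \ref{lem:supp} and \eqref{rhoup}. The lower bound on $|p|$ follows from (i). The lower bound on $\rho$ follows from (ii), because the region $\frac M{4\pi}\log t\leq X\leq\frac M{2\pi}\log t$ carries asymptotically half the charge of $\rho_*$, and $\rho_*\geq ct^{-2}\log^2t$ there. Finally, $X$ is bounded in the cone $|x|\leq\kappa t$, so $|E|+|B|\leq C_\kappa t^{-1}|U|$, and \eqref{boot2} applies.
\end{proof}

\subsection{Asymptotics of the distribution function}

\begin{proof}[Proof of Theorem \ref{thm:scat}]
Let $u$ be the reference stream. It has the stated properties by Lemma \ref{lem:struct} and Proposition \ref{prop:global}. Along \eqref{char}, set $\eta=s(w-u(\tau,y))$. Subtracting \eqref{stream} and using $\curl u=-\B$, we obtain in an orthonormal frame
\[
\dot y=\hat w,\qquad\dot\eta_i=-s\big(\nabla_{\hat w-v}u+\B(\hat w-v)^\perp\big)_i=-s\,(\hat w-v)\cdot\nabla_iu .
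\]
After identifying $T\Hy$ with $T^*\Hy$, this is the Hamiltonian system with Hamiltonian $s(\la u+\eta/s\ra-\la u\ra)$.

The map $y=Y_\tau(\alpha)$, $\eta=dY_\tau(\alpha)^{-T}\zeta$ is the Hamiltonian flow of $v\cdot\eta$. Hence the left side $g(\tau,\alpha,\zeta)$ of \eqref{scat} satisfies $\pr_\tau g+\{g,\mathcal K\}=0$, where $\{\cdot,\cdot\}$ is the canonical Poisson bracket and
\[
\mathcal K=s\big(\la u+\eta/s\ra-\la u\ra\big)-v\cdot\eta=\frac1s\int_0^1(1-\sigma)\,\big(\pr_w^2\la w\ra\big)\big|_{w=u+\sigma\eta/s}(\eta,\eta)\,d\sigma .
\]

We have $\int_0^\tau\lambda=o(\tau)$, and $\|u\|_{C^4}\leq Ce^{o(\tau)}$ by Lemma \ref{lem:H6}. Differentiating the flow equation shows that $dY_\tau$, its inverse, and their first two covariant derivatives are bounded by $Ce^{o(\tau)}$. So $\mathcal K$ and its first two derivatives, in the horizontal and vertical directions of $T\Hy$, are bounded by $Ce^{-\tau+o(\tau)}\la\zeta\ra^2$.

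Since $|\dot\eta|\leq\lambda|\eta|$, we have $|\zeta|\leq Ce^{o(\tau)}$ on the support of $g$. The Hamiltonian vector field of $\mathcal K$ is therefore integrable in $\tau$ on this support, which thus stays in a fixed compact set. On that set the vector field has $C^1$ norm at most $Ce^{-\tau+o(\tau)}$. Gr\"onwall's inequality bounds $\|\nabla_{\alpha,\zeta}g\|_{L^\infty}$ uniformly in $\tau$, and then
\[
\|\pr_\tau g\|_{L^\infty}\leq Ce^{-\tau+o(\tau)} .
\]
Integrating from $\tau$ to $\infty$ gives \eqref{scat}, with a compactly supported Lipschitz limit $f_\infty$.

Finally, $d\alpha\,d\zeta=s^2\,dy\,dw$. For $q<\infty$, the integral $s^2\iint f^q\,dy\,dw$ is the flux of the conserved current $\int(1,\hat p)f^q\,dp$ through a hyperboloid, so it equals $\|f_0\|_{L^q}^q$. The maximum of $f$ is conserved as well. Passing to the limit gives $\|f_\infty\|_{L^q}=\|f_0\|_{L^q}$ for $1\leq q\leq\infty$.
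\end{proof}

\begin{thebibliography}{99}
\bibitem{BKM} J.~T. Beale, T. Kato and A. Majda, \textit{Remarks on the breakdown of smooth solutions for the 3-D Euler equations}, Comm. Math. Phys. \textbf{94} (1984), 61--66.
\bibitem{BMP} J. Ben-Artzi, B. Morisse and S. Pankavich, \textit{Asymptotic growth and decay of two-dimensional symmetric plasmas}, arXiv:2202.03717.
\bibitem{BLL} A.~L. Bertozzi, T. Laurent and F. L\'eger, \textit{Aggregation and spreading via the Newtonian potential: the dynamics of patch solutions}, Math. Models Methods Appl. Sci. \textbf{22} (2012), 1140005.
\bibitem{Big} L. Bigorgne, \textit{Global existence and modified scattering for the solutions to the Vlasov--Maxwell system with a small distribution function}, Anal. PDE \textbf{18} (2025).
\bibitem{BGP} F. Bouchut, F. Golse and C. Pallard, \textit{Nonresonant smoothing for coupled wave + transport equations and the Vlasov--Maxwell system}, Rev. Mat. Iberoamericana \textbf{20} (2004), 865--892.
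\bibitem{BG} H. Brezis and T. Gallouet, \textit{Nonlinear Schr\"odinger evolution equations}, Nonlinear Anal. \textbf{4} (1980), 677--681.
\bibitem{DR} J. Dolbeault and G. Rein, \textit{Time-dependent rescalings and Lyapunov functionals for the Vlasov--Poisson and Euler--Poisson systems, and for related models of kinetic equations, fluid dynamics and quantum physics}, arXiv:math/9910041.
\bibitem{Du} P.~L. Duren, \textit{Theory of $H^p$ spaces}, Academic Press, New York, 1970.
\bibitem{GM} P. Germain and N. Masmoudi, \textit{Global existence for the Euler--Maxwell system}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014), 469--503.
\bibitem{GSc} R.~T. Glassey and J. Schaeffer, \textit{The relativistic Vlasov--Maxwell system in two space dimensions, I and II}, Arch. Rational Mech. Anal. \textbf{141} (1998), 331--354 and 355--374.
\bibitem{GSt86} R.~T. Glassey and W.~A. Strauss, \textit{Singularity formation in a collisionless plasma could occur only at high velocities}, Arch. Rational Mech. Anal. \textbf{92} (1986), 59--90.
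\bibitem{GSt87} R.~T. Glassey and W.~A. Strauss, \textit{Absence of shocks in an initially dilute collisionless plasma}, Comm. Math. Phys. \textbf{113} (1987), 191--208.
\bibitem{Gr} E. Grenier, \textit{Oscillations in quasineutral plasmas}, Comm. Partial Differential Equations \textbf{21} (1996), 363--394.
\bibitem{HX1} W. Huang and M. Xie, \textit{Long-time dynamics of Vlasov--Hartree systems across the Coulomb threshold}, arXiv:2608.04402.
\bibitem{HX2} W. Huang and M. Xie, \textit{A common structure for modified scattering: Vlasov--Riesz, Hartree, and their coupling}, arXiv:2610.02643.
\bibitem{IRW} M. Iacobelli, S. Rossi and K. Widmayer, \textit{On the stability of vacuum in the screened Vlasov--Poisson equation}, J. London Math. Soc. \textbf{113} (2026), e70426.
\bibitem{Kl} S. Klainerman, \textit{Global existence of small amplitude solutions to nonlinear Klein--Gordon equations in four space-time dimensions}, Comm. Pure Appl. Math. \textbf{38} (1985), 631--641.
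\bibitem{LS} J. Luk and R.~M. Strain, \textit{Strichartz estimates and moment bounds for the relativistic Vlasov--Maxwell system}, Arch. Ration. Mech. Anal. \textbf{219} (2016), 445--552.
\bibitem{MPB} G. Mattingly, S. Pankavich and J. Ben-Artzi, \textit{Sharp time decay and scattering of small data solutions to the relativistic Vlasov--Maxwell system}, arXiv:2609.29013.
\bibitem{Za} V.~E. Zakharov, \textit{Benney equations and quasiclassical approximation in the method of the inverse problem}, Funct. Anal. Appl. \textbf{14} (1980), 89--98.
\end{thebibliography}
\end{document}
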